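\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{A non-McDuff factor with McDuff tensor square}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Marrakchi (\cite{Marrakchi}) conjectured that a tensor product of two II$_1$ factors is McDuff only if one of them is. Equivalently, commutativity of central sequence algebras should pass to tensor products. We disprove this conjecture:

\medskip

There is a separable II$_1$ factor $M$ such that $M$ is not McDuff

but $M\vt M$ is.

\medskip

\noindent More generally, we attach a non-McDuff factor $M_J$ to every set $J\subseteq\mathbb N$, in such a way that a finite tensor product of these factors is McDuff exactly when two of the sets have infinite intersection.

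\noindent Non-commutativity is detected by a central sequence of nearly square-zero elements, which can be formed in the tensor square but not in $M$.
\end{abstract}

\maketitle

\section*{Introduction}

A bounded sequence $(x_n)$ in a II$_1$ factor $M$ is central if
$$\|[x_n,a]\|_2\to 0\quad\text{for all } a\in M.$$
Along a free ultrafilter $\omega$, such sequences form the central sequence algebra $M_\omega=M'\cap M^\omega$. Two basic properties of a separable factor can be read off from it. The factor has property Gamma of Murray and von Neumann (\cite{MvN}) when $M_\omega\neq\mathbb C$. It is McDuff, meaning that it absorbs the hyperfinite II$_1$ factor tensorially, when $M_\omega$ is not abelian (\cite{McDuff}).

Connes proved that triviality of $M_\omega$ and $N_\omega$ implies triviality of $(M\vt N)_\omega$ (\cite{Connes}). The corresponding question for commutativity is delicate, because $(M\vt N)_\omega$ need not be the tensor product of $M_\omega$ and $N_\omega$, as was shown by Fang, Ge and Li (\cite{FGL}). Wu and Yuan gave a sufficient condition for $(M\vt N)_\omega$ to be abelian (\cite{WuYuan}). Marrakchi then solved the parallel problem in ergodic theory: a product of two ergodic II$_1$ equivalence relations is stable only if one of them is. He conjectured (\cite[Conjecture D]{Marrakchi}) that
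$$M\vt N \text{ is McDuff}\iff M \text{ is McDuff or } N \text{ is McDuff}.$$
He proved this when $M_\omega\subseteq A^\omega$ for an abelian subalgebra $A\subseteq M$, and also when $(M\vt N)_\omega$ is a factor (\cite[Theorems E and F]{Marrakchi}). To our knowledge these are the strongest earlier results.

The C*-algebraic analogue holds as well. By a theorem of Enders and Shulman (\cite{EndersShulman}), a separable C*-algebra has abelian central sequence algebra precisely when it is generated by abelian elements, and this condition passes to tensor products.

We show that for II$_1$ factors the conjecture fails, even for $M=N$.\\

\noindent{\bf Main Theorem.} There is a separable II$_1$ factor $M$ such that $M_\omega$ is abelian and $(M\vt M)_\omega$ is not. Thus $M$ is not McDuff, while $M\vt M$ is.\\

As in \cite{EndersShulman}, non-commutativity is detected by approximately central nilpotent elements. There the existence of these is decided by the ranks of elements of the algebra. (Square-zero elements also appear in the local criterion \cite[Theorem C]{Marrakchi}.) In the tracial setting the role of rank is taken by the trace of a projection. A square-zero matrix unit which is summed over $N$ commuting positions becomes almost normal for large $N$. It stays close to being square-zero if we first multiply it by a projection of trace well below $1/N$, since then two positions are seldom occupied together. In a tensor square there are $N^2$ positions. So we look for two algebras that have no almost invariant projections of trace about $1/N$, although their tensor product has one of trace about $1/N^2$.

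\medskip

This is carried out in three steps, all in finite dimensions.

\medskip

\begin{itemize}
\item Step 1: Construct a graded algebra $A$ whose elements of degree at most $k$ satisfy $\|xy\|_2\le C\|x\|_2\|y\|_2$ with $C$ polynomial in $k$, and likewise in a prescribed tensor power of $A$.
\end{itemize}

\medskip

\noindent This is an analogue of Haagerup's inequality for free groups (\cite{Haagerup}). We take symmetries that commute up to random signs, as in the models of Speicher and Biane (\cite{Speicher}, \cite{Biane}), and deform their algebra by a projective representation of a group permuting them. The deformation prevents an element of $A$ from being concentrated on a few generators.

\medskip

\begin{itemize}
\item Step 2: Find projections in $A\otimes A^{\op}$ whose trace is exponentially small in their typical degree.
\end{itemize}

\medskip

\noindent In $A\otimes A^{\op}$ the signs can be made to cancel, and an approximately Gaussian element appears. The idea of pairing a random object with its conjugate comes from the counterexamples to additivity for quantum channels (\cite{HaydenWinter}; see \cite{Collins} for the use of Haagerup's inequality there). The two sets of generators are aligned by means of the basis used in superdense coding (\cite{BennettWiesner}).

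\medskip

\begin{itemize}
\item Step 3: Pass to a symmetric tensor power of $A\otimes M_2$, so that almost invariant elements almost commute, while a nearly square-zero element survives in the product with the opposite algebra.
\end{itemize}

\medskip

\noindent The gap between the polynomial bound of Step 1 and the exponential bound of Step 2 leaves room to choose the number $N$ of positions.

\medskip

Section 1 collects what we need about central sequences, nilpotents and almost commutative subspaces. Section 2 contains a probabilistic estimate, from which Step 1 is deduced in Section 3. Steps 2 and 3 occupy Sections 4 and 5. In Section 6 the finite-dimensional algebras are assembled into factors, which gives the Main Theorem and its extension to families.

\section{Preliminaries}

\subsection{Central sequence algebras}
A {\it tracial algebra} is a von Neumann algebra with a faithful normal tracial state, always denoted by $\tau$. We write $\|x\|_q=\tau(|x|^q)^{1/q}$ and $\langle x,y\rangle=\tau(y^*x)$. Separable means having separable predual. We fix a free ultrafilter $\omega$ on $\mathbb N$.

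\begin{theorem}[\cite{McDuff}]\label{McDuffThm}
A separable II$_1$ factor $M$ is McDuff if and only if $M_\omega$ is not abelian.
\end{theorem}

We will use sequences that are bounded only in $\|\cdot\|_4$. Let $\mathcal B$ be the tracial ultraproduct of algebras $B_n$, and let $x_n\in B_n$ satisfy $\|x_n\|_4\le c$. Then
$$\|x_n-x_n1_{[0,r]}(|x_n|)\|_2\le c^2/r\qquad(r>0),$$
so $(x_n)$ defines an element $x\in L^2(\mathcal B)$. Sums, adjoints and products with bounded sequences are computed termwise. Multiplication $L^2\times L^2\to L^1$ is continuous, so for two such sequences
\begin{equation}\label{limits}
\begin{gathered}
\|x\|_q=\lim_\omega\|x_n\|_q\quad(q=1,2),\\
\|[x,y]\|_1=\lim_\omega\|[x_n,y_n]\|_1,\qquad \|xy\|_2\le\lim_\omega\|x_ny_n\|_2.
\end{gathered}
\end{equation}
The last inequality holds because $\tau(xyz)=\lim_\omega\tau(x_ny_nz_n)$ for every $z=(z_n)\in\mathcal B$.

\subsection{Nearly square-zero elements}
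A commutative algebra of operators has no non-zero element of square zero. We need a quantitative form of this. If $x$ is normal, then H\"older's inequality gives
\begin{equation}\label{Holder}
\|x\|_2^3\le\|x\|_1\|x\|_4^2=\|x\|_1\|x^2\|_2.
\end{equation}

\medskip

\noindent{\bf Definition} An element $x$ is {\it nearly square-zero} if $\|x\|_1\|x^2\|_2\le\frac12\|x\|_2^3$.

\medskip

\noindent This condition does not change when the trace is rescaled.

\begin{lemma}\label{test}
Let $M$ be a separable II$_1$ factor and let $x_n\in M$ be nearly square-zero, with $\|x_n\|_4\le1$ and $\inf_n\|x_n\|_2>0$. If $\|[x_n,a]\|_2\to0$ for all $a$ in a self-adjoint generating subset of $M$, then $M$ is McDuff.
\end{lemma}

\begin{proof}
By (\ref{limits}) the sequence defines a non-zero, nearly square-zero $x\in L^2(M^\omega)$. The left and right actions of $M$ on $L^2(M^\omega)$ are normal, so $x$ commutes with all of $M$. By uniqueness of the polar decomposition, $x\in L^2(M_\omega)$. By (\ref{Holder}) it is not normal. Hence $M_\omega$ is not abelian.
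\end{proof}

\subsection{Almost commutative subspaces}
For a subspace $E$ of a tracial algebra put
$$\gamma(E)=\sup\{\|[x,y]\|_1\;|\;x,y\in E,\ \|x\|_2\le 1,\ \|y\|_2\le1\}.$$
Smallness of $\gamma$ survives tensor products if one subspace is chosen after the other.

\begin{lemma}\label{successive}
Let $F$ be a subspace of a finite-dimensional tracial algebra $P$, and let $c,\eta>0$. There is $\epsilon>0$ with the following property. If $E$ is a self-adjoint subspace of a tracial algebra, $\gamma(E)\le\epsilon$, and $\|x\|_4\le c\|x\|_2$ for all $x\in E$, then $\gamma(F\otimes E)\le\gamma(F)+\eta$.
\end{lemma}

\begin{proof}
Otherwise there are such subspaces $E_n\subseteq B_n$ with $\gamma(E_n)\to0$, and unit vectors $x_n,y_n\in F\otimes E_n$ with $\|[x_n,y_n]\|_1>\gamma(F)+\eta$. Expand $x_n$ and $y_n$ in an orthonormal basis of $F$. The real and imaginary parts of the coefficients lie in $E_n$ and have $4$-norm at most $c$. They define finitely many self-adjoint elements of $L^2(\mathcal B)$. By (\ref{limits}) these commute in the algebra of operators affiliated with $\mathcal B$. Their resolvents therefore commute, and they all belong to $L^2$ of an abelian subalgebra $L^\infty(X,\mu)\subseteq\mathcal B$.

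So the limits $x,y\in L^2(P\otimes\mathcal B)$ are unit vectors in $L^2(X,\mu;F)$, and
$$\|[x,y]\|_1=\int\|[x(t),y(t)]\|_1\,d\mu(t)\le\gamma(F)\int\|x(t)\|_2\|y(t)\|_2\,d\mu(t)\le\gamma(F).$$
This contradicts (\ref{limits}).
\end{proof}

By a {\it Markov map} on a tracial algebra $B$ we mean a normal, unital, completely positive, trace-preserving map $\Phi$ which is a positive self-adjoint operator on $L^2(B)$. It is {\it ergodic} if its only fixed vectors are the scalars. For finite-dimensional $B$, let $E(\Phi)$ be the span of the eigenvectors of $\Phi$ with eigenvalue at least $1/2$. This is a self-adjoint subspace containing $1$.

\section{Random signs}

Let $p$ be an odd prime, $\zeta=e^{2\pi i/p}$ and $G=(\mathbb Z/p)^2$, with the standard symplectic form $g\wedge h$. Let $w_g\in M_p$, $g\in G$, be the products of powers of the clock and shift matrices. These unitaries form an orthonormal basis of $M_p$, and
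$$w_0=1,\qquad w_gw_h\in\mathbb Tw_{g+h},\qquad \alpha_h(w_g):=w_hw_gw_h^*=\zeta^{h\wedge g}w_g.$$
Fix $t\in\mathbb N$ and put $Q=M_p^{\otimes t}$. For $g,h\in G^t$ we write $w_g=\bigotimes_i w_{g_i}$, $\alpha_h=\bigotimes_i\alpha_{h_i}$ and $h\wedge g=\sum_ih_i\wedge g_i$. Every character of $G^t$ occurs exactly once in $Q$. In particular $\EE_h\,\alpha_h(q)=\tau(q)1$, where $\EE$ denotes the uniform average.

Let $\Omega$ be the set of functions $\theta\colon G\to\{\pm1\}$ with $\theta(0)=1$ and $\theta(-g)=\theta(g)$, equipped with the uniform measure. A {\it $k$-pattern} is a tuple $D=(D_1,\dots,D_t)$ of subsets of $G$, each with at most $k$ elements and not all empty. Put
$$\theta_D(h)=\prod_{i=1}^t\prod_{d\in D_i}\theta(h_i+d),\qquad h\in G^t.$$

\begin{theorem}\label{signs}
Let $t,k\in\mathbb N$ and $\epsilon>0$. For every sufficiently large prime $p$ there is $\theta\in\Omega$ such that
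$$\Big|\EE_{h\in G^t}\,\theta_D(h)\,\langle q_1\alpha_h(q_2),\,\alpha_h(q_3)q_4\rangle\Big|\le\epsilon\,\|q_1\|_2\|q_2\|_2\|q_3\|_2\|q_4\|_2$$
for all $k$-patterns $D$ and all $q_1,\dots,q_4\in Q$.
\end{theorem}

There are too few random signs for a union bound over the $q_i$. Instead we take several copies of these vectors and estimate the norm of one matrix on a symmetric subspace. This device is familiar from symmetric extensions of states and from the study of random tensors (\cite{DPS}, \cite{WEM}). The moments of the matrix are estimated in the Fourier basis of $L^2(\Omega)$, in the spirit of Zhandry's recording method (\cite{Zhandry}).

Define $V,V'\colon Q\otimes Q\to L^2(G^t;Q)$ by
$$V(q\otimes q')(h)=q\,\alpha_h(q'),\qquad V'(q\otimes q')(h)=\alpha_h(q')\,q.$$
Both maps are isometric because $\EE_h\alpha_h=\tau(\cdot)1$. They are unitary because the dimensions agree. For $g\in G^t$,
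\begin{equation}\label{character}
\zeta^{h\wedge g}\,V(q\otimes q')(h)=V(qw_g^*\otimes w_gq')(h).
\end{equation}

\begin{lemma}\label{spread}
Let $q,q'\in Q$ be unit vectors, and let $\mu$ be the probability measure on $G^t$ with density $\|q\alpha_h(q')\|_2^2$. For $c\in G$ and $i\ne1$, each of the sets $\{h_1=c\}$, $\{h_1+h_i=c\}$, $\{h_1-h_i=c\}$ has $\mu$-measure at most $1/p$.
\end{lemma}

\begin{proof}
Write the set as $\{\sum_j\epsilon_jh_j=c\}$ with $\epsilon_j\in\{0,\pm1\}$. For $g\in G$ let $\tilde g=(\epsilon_1g,\dots,\epsilon_tg)$. The indicator of the set is $p^{-2}\sum_g\zeta^{-c\wedge g}\zeta^{h\wedge\tilde g}$. By (\ref{character}) its measure is at most
$$p^{-2}\sum_{g\in G}|\tau(q^*qw_{\tilde g}^*)|\,|\tau(q'q'^*w_{\tilde g})|.$$
Since $\sum_j\epsilon_j^2\in\{1,2\}$ is non-zero modulo $p$, the algebra spanned by the $w_{\tilde g}$ has trivial center. So they form an orthonormal basis of a copy of $M_p$. Any state $\varphi$ of this copy satisfies $\sum_g|\varphi(w_{\tilde g})|^2\le p$. The Cauchy--Schwarz inequality finishes the proof.
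\end{proof}

Let $m\in\mathbb N$. The space $(Q\otimes Q)^{\otimes m}$ has $m$ first legs and $m$ second legs. Let $\mathcal S$ be the subspace of vectors invariant under all permutations of the second legs. Let $W$ and $W'$ be the restrictions of $V^{\otimes m}$ and $V'^{\otimes m}$ to $\mathcal S$. Their values are $Q^{\otimes m}$-valued functions of $\mathbf h=(h^1,\dots,h^m)\in(G^t)^m$. For $J\subseteq\{1,\dots,m\}$ and $\Lambda\subseteq G$, let $1_{J,\Lambda}$ be the indicator of
$$\{\mathbf h\;|\;h^a_1\in\Lambda\text{ for all }a\in J\}.$$

\begin{lemma}\label{monogamy}
If $m!\,|\Lambda|^2\le p$, then both $\|1_{J,\Lambda}W\|^2$ and $\|1_{J,\Lambda}W'\|^2$ are at most $2(m-|J|)!/m!$.
\end{lemma}

\begin{proof}
Since $V'(q\otimes q')(h)^*=V(q^*\otimes q'^*)(h)$, it suffices to treat $W$. For $g\in G$, let $U^{ab}_g$ multiply the $a$-th first leg on the right by $w^*_{(g,0,\dots,0)}$ and the $b$-th second leg on the left by $w_{(g,0,\dots,0)}$. By (\ref{character}), the operators
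$$\Pi^{ab}_c=p^{-2}\sum_{g\in G}\zeta^{-c\wedge g}U_g^{ab},\qquad c\in G,$$
are the mutually orthogonal projections $V^*1_{\{h_1=c\}}V$, acting on these two legs.

Let $b\neq b'$. Conjugation by $U^{ab'}_g$ takes $\Pi^{ab}_c$ to $\Pi^{ab}_{c+g}$, so $\Pi_c^{ab}U_g^{ab'}\Pi_c^{ab}=0$ for $g\ne0$. Hence $\Pi^{ab}_c\Pi^{ab'}_{c'}\Pi^{ab}_c=p^{-2}\Pi^{ab}_c$. The projections $P^{ab}=\sum_{c\in\Lambda}\Pi_c^{ab}$ therefore satisfy
$$\|P^{ab}P^{ab'}\|\le|\Lambda|^2/p.$$

For an injection $\sigma\colon J\to\{1,\dots,m\}$, the product $P_\sigma=\prod_{a\in J}P^{a\sigma(a)}$ is a projection, since its factors act on different legs. For $\sigma\ne\sigma'$ we get $\|P_\sigma P_{\sigma'}\|\le|\Lambda|^2/p$. The norm of $\sum_\sigma P_\sigma$ equals that of the block matrix $(P_\sigma P_{\sigma'})$, so it is at most $1+m!|\Lambda|^2/p\le2$. For $\psi\in\mathcal S$, each of the $m!/(m-|J|)!$ numbers $\|P_\sigma\psi\|^2$ equals $\|1_{J,\Lambda}W\psi\|^2$. The claim follows.
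\end{proof}

\begin{proof}[Proof of Theorem \ref{signs}]
Choose $m$ so that $\beta:=2^{m+1}/\sqrt{m!}\le\epsilon^m/4$. Put $r=mtk$ and $n=\lceil(\log p)^2\rceil$. Let $p$ be so large that $m!(2nr)^2\le p$.

Fix a $k$-pattern $D$. After renumbering the tensor factors of $Q$ we may pick $d_0\in D_1$. Call $\mathbf h$ {\it good} if, for every $a$, the element $h_1^a+d_0$ is non-zero and differs from $\pm(h_i^b+d)$ whenever $d\in D_i$ and $(b,i,d)\ne(a,1,d_0)$.

The monomials $\theta^F=\prod_{g\in F}\theta(g)$, where $F\subseteq(G\setminus\{0\})/\pm$, form an orthonormal basis of $L^2(\Omega)$. We call $|F|$ the degree of $\theta^F$. Write
$$\prod_{a=1}^m\theta_D(h^a)=\theta^{C(\mathbf h)},\qquad|C(\mathbf h)|\le r.$$
If $\mathbf h$ is good, then $C(\mathbf h)$ contains the class of $h_1^a+d_0$ for every $a$. Define an operator on $\mathcal S$ by
$$X_D(\theta)=W'^*\,1_{\rm good}\,\theta^{C(\cdot)}\,W.$$
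We also regard $X_D$ as a multiplication operator on $L^2(\Omega;\mathcal S)$.

We claim that its compression to the polynomials of degree at most $nr$ has norm at most $\beta$. Let $\psi=\sum_F\theta^F\psi_F$ and $\psi'=\sum_F\theta^F\psi_F'$ be two such polynomials. Then
$$\langle X_D\psi,\psi'\rangle=\EE_{\mathbf h}\,1_{\rm good}(\mathbf h)\sum_F\big\langle(W\psi_F)(\mathbf h),(W'\psi'_{F'})(\mathbf h)\big\rangle,\qquad F'=F\triangle C(\mathbf h).$$
Let $\Lambda_F$ be the set of $c\in G$ for which the class of $c+d_0$ lies in $F$, so that $|\Lambda_F|=2|F|$. For good $\mathbf h$, each $h_1^a$ lies in exactly one of $\Lambda_F$ and $\Lambda_{F'}$. Hence
$$|\langle X_D\psi,\psi'\rangle|\le\sum_{J\subseteq\{1,\dots,m\}}\EE_{\mathbf h}\sum_F\|(1_{J,\Lambda_F}W\psi_F)(\mathbf h)\|\;\|(1_{J^c,\Lambda_{F'}}W'\psi'_{F'})(\mathbf h)\|.$$
For fixed $\mathbf h$ the map $F\mapsto F'$ is a bijection. The Cauchy--Schwarz inequality and Lemma \ref{monogamy} now give
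$$|\langle X_D\psi,\psi'\rangle|\le\sum_J\frac{2\sqrt{(m-|J|)!\,|J|!}}{m!}\,\|\psi\|\|\psi'\|\le\beta\|\psi\|\|\psi'\|,$$
as claimed.

Both $X_D$ and $X_D^*$ raise the degree by at most $r$. Let $\psi$ run through an orthonormal basis of $\mathcal S$, viewed as constant polynomials. The claim yields
$$\EE_\theta\|X_D(\theta)\|^{2n}\le\EE_\theta\operatorname{Tr}\big((X_D^*X_D)^n\big)=\sum_\psi\|\underbrace{\cdots X_DX_D^*X_D}_{n\text{ factors}}\psi\|^2\le p^{4tm}\beta^{2n}.$$
So $\|X_D(\theta)\|>2\beta$ has probability at most $p^{4tm}4^{-n}$. There are at most $(p^2+1)^{tk}$ patterns. By the choice of $n$, for large $p$ there is a $\theta$ with $\|X_D(\theta)\|\le2\beta$ for all $D$.

Fix this $\theta$, a pattern $D$ as above, and unit vectors $q_1,\dots,q_4$. The vectors $\psi=(q_1\otimes q_2)^{\otimes m}$ and $\psi'=(q_4\otimes q_3)^{\otimes m}$ belong to $\mathcal S$. The measure with density $\|(W\psi)(\mathbf h)\|^2$ is $\mu^{\otimes m}$, with $\mu$ as in Lemma \ref{spread}. If $\mathbf h$ is not good, it satisfies one of at most $3mr$ equations. Each of them has probability at most $1/p$ by Lemma \ref{spread}. Indeed, for $b\ne a$ we condition on $h^b$; for $b=a$ and $i\neq 1$ the lemma applies directly; and the remaining equations are either impossible or determine $h^a_1$, since $p$ is odd. Thus
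$$|\langle\theta_DV(q_1\otimes q_2),V'(q_4\otimes q_3)\rangle|^m=|\langle\theta^{C(\cdot)}W\psi,W'\psi'\rangle|\le2\beta+\sqrt{3mr/p}.$$
For large $p$ this is at most $\epsilon^m$.
\end{proof}

\section{The algebras $A_\theta$ and a Haagerup inequality}

For $\theta\in\Omega$, let $C_\theta$ be the twisted group algebra of $(\mathbb Z/2)^G$ generated by self-adjoint unitaries $u_e$, $e\in G$, with
$$u_eu_f=\theta(f-e)\,u_fu_e.$$
The products of distinct generators, taken in a fixed order, form an orthonormal basis for the canonical trace. We give a product of $l$ distinct generators {\it degree} $l$, and we give $M_p$ degree $0$.

\medskip

\noindent{\bf Definition} The algebra $A=A_\theta$ is the fixed point algebra of the action of $G$ on $C_\theta\otimes M_p$ given by $u_e\otimes q\mapsto u_{e+g}\otimes\alpha_g(q)$.

\medskip

The action preserves degrees, so $A$ is the orthogonal sum of its homogeneous parts. Let $A_{\le k}$ be the sum of those of degree at most $k$. For $\nu>0$, let $\Psi_\nu$ multiply elements of degree $l$ by $e^{-\nu l}$. On $C_\theta\otimes M_p$ this is the average of the automorphisms $u_e\mapsto\pm u_e$, with independent signs of mean $e^{-\nu}$. Hence $\Psi_\nu$ is a Markov map on $A$, and also on $A^{\op}$.

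\begin{theorem}\label{RD}
Let $t,k\in\mathbb N$. For every sufficiently large prime $p$ there is $\theta\in\Omega$ such that $A=A_\theta$ satisfies
$$\|xy\|_2\le4(2k+1)^{2t}\,\|x\|_2\|y\|_2\qquad\text{for all }x,y\in(A_{\le k})^{\otimes t}.$$
\end{theorem}

We view $A^{\otimes t}$ as the fixed point algebra of $G^t$ in $C_\theta^{\otimes t}\otimes Q$. Degrees are now multi-indices $a=(a_1,\dots,a_t)$. Factorials and binomial coefficients of multi-indices are products over the $t$ components.

A {\it word} of length $a$ is an element $e\in G^{a_1}\times\dots\times G^{a_t}$. It is {\it simple} if no component contains a letter twice. Let $u_e\in C_\theta^{\otimes t}$ be the tensor product of the $t$ corresponding ordered products of generators. Concatenation $ef$ and reversal $\check e$ are defined componentwise, so that $u_{ef}=u_eu_f$ and $u_{\check e}=u_e^*$. The group $G^t$ acts on words by translating the letters, and $S_a=\prod_iS_{a_i}$ acts by permuting them.

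Let $H_a$ be the space of $Q$-valued functions $\xi$ on words of length $a$ with
$$\xi(e+h)=\alpha_h(\xi(e)),\qquad h\in G^t,$$
normed by $\|\xi\|^2=\sum_e\|\xi(e)\|_2^2$. Let $H^0_a$ be the subspace of functions supported on simple words. For $\xi,\xi'\in H_a$ we have
\begin{equation}\label{scalar}
\sum_e\xi'(e)^*\xi(e)=\sum_e\xi(e)\xi'(e)^*=\langle\xi,\xi'\rangle1,
\end{equation}
because both sums are $\alpha$-invariant. Consequently the product $(\xi\eta)(ef)=\xi(e)\eta(f)$ defines an isometry $H_a\otimes H_b\to H_{a+b}$. Since $Q$ contains each character of $G^t$ once, $\dim H_a$ is the number of words of length $a$. So this isometry is onto, and we identify the two spaces. Subwords of simple words are simple, whence $H^0_{a+b}\subseteq H_a^0\otimes H_b^0$.

For $\sigma\in S_a$ we have $u_{\sigma e}=\pm u_e$, with a sign that is invariant under translations. The formula
$$u_{\sigma e}\otimes(\pi_\sigma\xi)(\sigma e)=u_e\otimes\xi(e)$$
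therefore defines a unitary representation $\pi$ of $S_a$ on $H_a$, preserving $H_a^0$. The subgroup $S_a\times S_b\subseteq S_{a+b}$ acts on $H_a\otimes H_b$ by the tensor product representation. All other permutations move product vectors far from all product vectors, as we show next.

\begin{lemma}\label{crossing}
Let $t,k\in\mathbb N$ and $\epsilon>0$. For every sufficiently large prime $p$ there is $\theta\in\Omega$ such that
$$|\langle\pi_\sigma(\xi\eta),\xi'\eta'\rangle|\le\epsilon\,\|\xi\|\|\eta\|\|\xi'\|\|\eta'\|$$
whenever $a_i+b_i\le2k$ for all $i$, $\sigma\in S_{a+b}\setminus(S_a\times S_b)$, $\xi,\xi'\in H^0_a$ and $\eta,\eta'\in H_b^0$.
\end{lemma}

\begin{proof}
Take $p>4^{4k}$ large, and take $\theta$ from Theorem \ref{signs} for $k^2$-patterns.

Suppose first that $a=b=c\neq0$ and that $\sigma$ is the flip $ef\mapsto fe$. Denote $\pi_\sigma$ by $\pi_{\rm flip}$, and write $u_eu_f=\kappa(e,f)u_fu_e$. Then
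$$\langle\pi_{\rm flip}(\xi\eta),\xi'\eta'\rangle=\sum_{e,f\text{ simple}}\kappa(e,f)\,\langle\xi(e)\eta(f),\xi'(f)\eta'(e)\rangle.$$
Let $O$ and $O'$ be the $G^t$-orbits of simple words $e$ and $f$. The part of the sum over $O\times O'$ equals
\begin{equation}\label{orbits}
|O||O'|\;\EE_h\,\kappa(e,f+h)\,\big\langle\xi(e)\,\alpha_h(\eta(f)),\ \alpha_h(\xi'(f))\,\eta'(e)\big\rangle.
\end{equation}
Here $\kappa(e,f+h)=\theta_D(h)$, where $D_i$ consists of the elements that occur an odd number of times as a letter of $f$ minus a letter of $e$, both taken from the $i$-th component.

We check that $D_i\neq\emptyset$ when $c_i>0$. The letters involved have at most $4k$ coordinates in $\mathbb Z/p$. By the pigeonhole principle, after multiplication by a common non-zero scalar all of these have integer representatives in $(-p/4,p/4)$. Distinct differences of the lifted letters then remain distinct modulo $p$. As the words are simple, the lexicographically largest difference occurs exactly once.

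So $D$ is a $k^2$-pattern. Since $\|\xi|_O\|^2=|O|\,\|\xi(e)\|_2^2$, Theorem \ref{signs} bounds the modulus of (\ref{orbits}) by $\epsilon\,\|\xi|_O\|\,\|\eta'|_O\|\,\|\eta|_{O'}\|\,\|\xi'|_{O'}\|$. Summing over $O$ and $O'$ with the Cauchy--Schwarz inequality settles this case.

In general we may multiply $\sigma$ on both sides by elements of $S_a\times S_b$. We can thus assume that $\sigma$ interchanges the last $c$ letters of the first block with the first $c$ letters of the second, for some multi-index $c\ne0$. Then $\pi_\sigma=1\otimes\pi_{\rm flip}\otimes1$ on $H_{a-c}\otimes H_{2c}\otimes H_{b-c}$. Expand $\xi,\xi'$ in an orthonormal basis of $H_{a-c}$, with coefficients $\xi_i,\xi_i'\in H^0_c$. Expand $\eta,\eta'$ in an orthonormal basis of $H_{b-c}$, with coefficients $\eta_j,\eta_j'\in H_c^0$. Then
$$|\langle\pi_\sigma(\xi\eta),\xi'\eta'\rangle|=\Big|\sum_{i,j}\langle\pi_{\rm flip}(\xi_i\eta_j),\xi_i'\eta_j'\rangle\Big|\le\epsilon\sum_i\|\xi_i\|\|\xi'_i\|\sum_j\|\eta_j\|\|\eta_j'\|,$$
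and we apply the Cauchy--Schwarz inequality once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RD}]
Put $n_0=4^{kt}$ and $\delta=n_0^{-3/2}$. Choose $\theta$ by Lemma \ref{crossing} with $\epsilon=\delta^2/n_0$.

Let $x\in A^{\otimes t}$ be homogeneous of degree $l$. For a word $e$ of length $l$ put
$$x_e=(\tau\otimes\id_Q)((u_e^*\otimes1)x),\qquad\hat x(e)=x_e/\sqrt{l!}.$$
Then $x=\frac1{l!}\sum_eu_e\otimes x_e$. The function $\hat x$ belongs to $H^0_l$, it is fixed by $\pi$, and $\|\hat x\|=\|x\|_2$. If $l=a+b$, let $X=(\hat x(e\check f))_{e,f}$ be the matrix over $Q$ whose rows and columns are indexed by words of lengths $a$ and $b$. We claim that, if all $l_i\le2k$, then
\begin{equation}\label{three}
\|X\|_3\le4^{1/3}\binom{a+b}{a}^{-1/2}\|x\|_2,
\end{equation}
where the norm of $X$ is taken with respect to $\operatorname{Tr}\otimes\tau$.

Assume $\|x\|_2=1$ and put $n=\binom{a+b}a\le n_0$. Take a Schmidt decomposition $\hat x=\sum_i\lambda_i\xi_i\eta_i$ in $H_a^0\otimes H_b^0$. By (\ref{scalar}), the columns $(\xi_i(e))_e$ are isometries with orthogonal ranges, and so are the adjoints of the rows $(\eta_i(\check f))_f$. Hence $\|X\|_3^3=\sum_i\lambda_i^3$.

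Let $x_0=\sum_{\lambda_i>\delta}\lambda_i\xi_i\eta_i$ and $\rho=\|x_0\|\le1$. Since $\sum_{\lambda_i>\delta}\lambda_i\le\rho^2/\delta$, Lemma \ref{crossing} gives
$$|\langle\pi_\sigma x_0,x_0\rangle|\le\epsilon\rho^4/\delta^2\le\rho^2/n\qquad\text{for }\sigma\notin S_a\times S_b.$$
Let $\sigma_1,\dots,\sigma_n$ represent the left cosets of $S_a\times S_b$ in $S_{a+b}$. As $\hat x$ is fixed by $\pi$,
$$\rho^2=\langle x_0,\hat x\rangle\le\Big\|\frac1n\sum_{j=1}^n\pi_{\sigma_j}x_0\Big\|\le\rho\sqrt{2/n}.$$
Therefore $\sum_i\lambda_i^3\le\rho^3+\delta\le(2^{3/2}+1)n^{-3/2}$, which proves (\ref{three}).

Now let $x,y,z$ be homogeneous, with all components of their degrees at most $2k$. Then $\langle xy,z\rangle=0$ unless the degrees have the form $a+b$, $b+c$ and $a+c$. In that case only pairs of monomials of $x$ and $y$ with exactly $b$ common letters contribute. Each such pair can be written, up to signs, as $u_{e\check f}$, $u_{f\check g}$ in $a!\,b!\,c!$ ways, and $u_{e\check f}u_{f\check g}=u_{e\check g}$. Since coefficients of non-simple words vanish,
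\begin{align*}
\langle xy,z\rangle&=\frac1{a!\,b!\,c!}\sum_{e,f,g}\tau(z_{e\check g}^*\,x_{e\check f}\,y_{f\check g})\\
&=\left[\binom{a+b}a\binom{b+c}b\binom{a+c}a\right]^{1/2}(\operatorname{Tr}\otimes\tau)(Z^*XY),
\end{align*}
where $X,Y,Z$ are the matrices attached to $x,y,z$. H\"older's inequality and (\ref{three}) give
$$|\langle xy,z\rangle|\le4\|x\|_2\|y\|_2\|z\|_2.$$
For general $x,y\in(A_{\le k})^{\otimes t}$, each of $x$, $y$ and $z=xy$ has at most $(2k+1)^t$ homogeneous components. Summing over them gives $\|xy\|_2\le4(2k+1)^{3t/2}\|x\|_2\|y\|_2$.
\end{proof}

\section{$A_\theta\otimes A_\theta^{\op}$ contains small almost invariant projections}

Theorem \ref{RD} applies to $A\otimes A$. The algebra $A\otimes A^{\op}$ behaves quite differently.

\begin{proposition}\label{projection}
Let $T\ge1$ and $\nu>0$. For every sufficiently large prime $p$ and every $\theta\in\Omega$ there is a non-zero projection $f\in A_\theta\otimes A_\theta^{\op}$ such that

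(i) $\tau(f)\le e^{-T^2/2}$;

(ii) $(\id\otimes\tau)(f)=\tau(f)1$ and $(\tau\otimes\id)(f)=\tau(f)1$;

(iii) $\langle(\Psi_\nu\otimes\Psi_\nu)f,f\rangle\ge(1-2T\sqrt\nu)\,\tau(f)$.
\end{proposition}

\begin{proof}
The algebra $C_\theta$ has an anti-automorphism fixing the generators. Together with transposition on $M_p$, it identifies $A^{\op}$ with the fixed point algebra of the action $u_e\otimes q\mapsto u_{e+h}\otimes\bar w_hq\bar w_h^*$. This identification preserves degrees. So $A\otimes A^{\op}$ is the fixed point algebra of $G\times G$ in $(C_\theta\otimes C_\theta)\otimes(M_p\otimes M_p)$.

Let $a\otimes\bar b\in M_p\otimes M_p$ act on $L^2(M_p)$ by $q\mapsto aqb^*$, and let $P_j\in M_p\otimes M_p$ be the projection onto $\mathbb Cw_j$. The $P_j$, $j\in G$, are orthogonal and sum to $1$. The element $(g,h)\in G\times G$ takes $P_j$ to $P_{j+g-h}$.

For fixed $j$, the symmetries $v_{j,e}=u_{e+j}\otimes u_e$, $e\in G$, commute, because the two commutation signs are equal. The element $(g,h)$ takes $v_{j,e}$ to $v_{j+g-h,\,e+h}$. For a function $\varphi$ on $\{\pm1\}^G$ put
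$$\iota(\varphi)=\sum_{j\in G}\varphi\big((v_{j,e})_{e\in G}\big)\otimes P_j.$$
Then $\iota$ is a unital $\ast$-homomorphism, and it takes translation-invariant functions into $A\otimes A^{\op}$. It takes a product of $l$ distinct coordinates to an element of degree $(l,l)$. Hence both partial traces of $\iota(\varphi)$ equal $(\EE\varphi)1$. For the same reason, for real $\varphi$,
$$\langle(\Psi_\nu\otimes\Psi_\nu)\iota(\varphi),\iota(\varphi)\rangle=\EE\,\varphi(\sigma)\varphi(\sigma'),$$
where $(\sigma_e,\sigma_e')$, $e\in G$, are independent pairs of uniform signs with correlation $e^{-2\nu}$.

Let $\varphi$ be the indicator of $\{\frac1p\sum_e\sigma_e>T\}$ and let $f=\iota(\varphi)$. Then (ii) holds. Since $|G|=p^2$, the central limit theorem gives, as $p\to\infty$,
$$\tau(f)\to\mathbb P(Z>T),\qquad\tau(f)-\langle(\Psi_\nu\otimes\Psi_\nu)f,f\rangle\to\mathbb P(Z>T\ge Z').$$
Here $Z,Z'$ are jointly Gaussian and standard, with correlation $e^{-2\nu}$. Neither quantity depends on $\theta$. We use the standard bounds
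$$\frac{e^{-T^2/2}}{2T\sqrt{2\pi}}\le\mathbb P(Z>T)\le\frac12e^{-T^2/2}.$$
For large $p$ they give $f\neq0$ and (i).

Write $e^{-2\nu}=\cos\phi$ with $0<\phi<\pi/2$. Then $\phi\le2\sqrt\nu$, because $\cos\phi\le e^{-\phi^2/2}$. In polar coordinates $(Z,Z')=(\rho\cos U,\rho\cos(U-\phi))$, with $U$ uniform and independent of $\rho$. The event $Z>T\ge Z'$ forces $\rho>T$, and for given $\rho$ it confines $U$ to a set of length at most $\phi$. So
$$\mathbb P(Z>T\ge Z')\le\frac\phi{2\pi}e^{-T^2/2}\le\sqrt{2/\pi}\cdot2T\sqrt\nu\;\mathbb P(Z>T).$$
As $\sqrt{2/\pi}<1$, (iii) holds for large $p$.
\end{proof}

\section{Small projections $\Rightarrow$ nearly square-zero elements}

We now combine the two previous sections. Note that the constant $c_K$ below does not depend on $\epsilon$.

\begin{theorem}\label{blocks}
For every integer $K\ge4$ there is $c_K>0$ with the following property. For every $\epsilon>0$ there are a finite-dimensional tracial algebra $B$, an ergodic Markov map $\Phi$ on $B$, and a nearly square-zero element $x\in B\otimes B$ such that

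(i) $\gamma(E(\Phi))\le\epsilon$, and $\|y\|_4\le c_K\|y\|_2$ for all $y\in E(\Phi)$;

(ii) $\|x\|_4\le1$, $\|x\|_2\ge\frac1{16}$ and $\langle(\Phi\otimes\Phi)x,x\rangle\ge(1-6K^{-1/2})\|x\|_2^2$.
\end{theorem}

\begin{proof}
Let $T\ge2$ be an integer, to be chosen large, and put
$$\delta=1/K,\qquad k=KT^2,\qquad\nu=1/k,\qquad t=2K.$$
Take $p$ so large that Theorem \ref{RD} and Proposition \ref{projection} both apply. Let $A=A_\theta$ and $f$ be as given there. Put
$$N=\Big\lfloor\tfrac12\tau(f)^{-1/2}\Big\rfloor,\qquad\lambda=\tfrac14N^2\tau(f).$$
Then $N\ge\frac14e^{T^2/4}$ and $\frac1{64}\le\lambda\le\frac1{16}$.

Let $\tilde A=A\otimes M_2$, with $M_2$ in degree $0$. Expanding in an orthonormal basis of $M_2^{\otimes t}$ consisting of unitaries, we obtain from Theorem \ref{RD} that
\begin{equation}\label{RD2}
\|yy'\|_2\le C\|y\|_2\|y'\|_2\quad\text{for }y,y'\in(\tilde A_{\le k})^{\otimes t},\qquad C=4^{t+1}(2k+1)^{2t}.
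\end{equation}
For fixed $K$ the constant $C$ is polynomial in $T$. Hence
\begin{equation}\label{gap}
CN^{-1/2}\to0\quad\text{as }T\to\infty.
\end{equation}

Let $B_0$ be the algebra of $S_N$-invariant elements of $\tilde A^{\otimes N}$. Put
$$\psi=(1-\delta)(\Psi_\nu\otimes\id_{M_2})+\delta\tau(\cdot)1,$$
and let $\Phi_0$ be the restriction of $\psi^{\otimes N}$ to $B_0$. Finally, let
$$B=B_0\oplus B_0^{\op},\qquad\Phi=(1-\delta)(\Phi_0\oplus\Phi_0)+\delta\tau(\cdot)1,$$
where each summand has trace $1/2$. Then $\Phi$ is an ergodic Markov map, and $E(\Phi)\subseteq E(\Phi_0)\oplus E(\Phi_0)$.

\medskip

{\bf Proof of (i).} Each $y\in\tilde A^{\otimes N}$ is an orthogonal sum of components $y_S$, $S\subseteq\{1,\dots,N\}$, where $y_S$ has its legs in $\ker\tau$ at the positions in $S$ and is scalar elsewhere. For a unit vector $y\in B_0$ and $|S|\le2K$, symmetry gives
\begin{equation}\label{components}
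\|y_S\|_2\le\binom N{|S|}^{-1/2}\le(2K)^KN^{-|S|/2}.
\end{equation}
On $S$-components of total degree $l$, the map $\psi^{\otimes N}$ is multiplication by $(1-\delta)^{|S|}e^{-\nu l}$. So elements of $E(\Phi_0)$ only have components with $|S|\le K$ and $l\le k$.

Let $y,y'\in E(\Phi_0)$ and $z\in B_0$ be unit vectors. Expand $\tau(yy'z)$ and $\tau(y'yz)$ into terms $\tau(y_Sy'_{S'}z_{S''})$ and $\tau(y'_{S'}y_Sz_{S''})$. These vanish if some position belongs to exactly one of $S,S',S''$. For the other triples, let $i$ be the number of positions belonging to exactly two of the sets, and $j$ the number belonging to all three. Then $i+j\le2K$ and $|S|+|S'|+|S''|=2i+3j$. There are at most $(3N)^iN^j$ triples with given $i$ and $j$. By (\ref{components}) there is a constant $d_K$, depending only on $K$, such that
$$\sum_{j=0}\|y_S\|_2\|y'_{S'}\|_2\|z_{S''}\|_2\le d_K,\qquad\sum_{j\ge1}\|y_S\|_2\|y'_{S'}\|_2\|z_{S''}\|_2\le d_KN^{-1/2},$$
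where the sums run over the triples with the indicated values of $j$.

Suppose $j=0$. Use self-adjoint orthonormal bases on the three disjoint sets of positions $S''\cap S$, $S\cap S'$ and $S'\cap S''$. The coefficients of $y_S$, $y'_{S'}$, $z_{S''}$ form matrices $Y,Y',Z$, and
$$\tau(y_Sy'_{S'}z_{S''})=\operatorname{Tr}(YY'Z)=\tau(y'_{S'}y_Sz_{S''}).$$
So these terms cancel in $\tau([y,y']z)$, and their modulus is at most the product of the three $2$-norms.

Suppose $j\ge1$. Since $|S\cup S'|\le t$, inequality (\ref{RD2}) bounds both terms by $C$ times that product. Taking the supremum over $z$, we get
$$\|[y,y']\|_2\le2d_KCN^{-1/2},\qquad\|yy'\|_2\le d_K(1+CN^{-1/2}).$$
By (\ref{gap}) we can fix $T$ so that $\gamma(E(\Phi_0))\le\epsilon$ and $\|y\|_4^2=\|y^*y\|_2\le2d_K\|y\|_2^2$ on $E(\Phi_0)$. The same bounds hold in $B_0^{\op}$. Averaging over the two summands gives (i), with $c_K=2\sqrt{d_K}$.

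\medskip

{\bf Proof of (ii).} The matrix unit $e_{12}$ is a square-zero partial isometry both in $M_2$ and in $M_2^{\op}$. So
$$v=f\otimes e_{12}\otimes e_{12}\in\tilde A\otimes\tilde A^{\op}$$
is a square-zero partial isometry with $\|v\|_1=\|v\|_2^2=\tau(f)/4$. Let $v_{ij}$ and $f_{ij}$ be the copies of $v$ and $f$ placed at position $i$ of $\tilde A^{\otimes N}$ and position $j$ of $(\tilde A^{\op})^{\otimes N}$. Define
$$x=\sum_{i,j=1}^Nv_{ij}\in B_0\otimes B_0^{\op}.$$
For now we compute norms with the tracial state of this algebra.

The torus $\mathbb T^N\times\mathbb T^N$ acts on $\tilde A^{\otimes N}\otimes(\tilde A^{\op})^{\otimes N}$ by multiplying the $2N$ copies of $e_{12}$ by scalars. Elements of different weights are orthogonal. The weight of $v_{ij}$ is $(\mathbf e_i,\mathbf e_j)$, where $\mathbf e_i$ are the standard generators of $\mathbb Z^N$. Hence
$$\|x\|_2^2=\lambda,\qquad\|x\|_1\le\lambda.$$

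The product $v_{ij}v_{i'j'}$ vanishes if $i=i'$ or $j=j'$. Otherwise it has $2$-norm $\tau(f)/4$. The non-zero products fall into at most $N^4/4$ weights, with four products in each. So $\|x^2\|_2^2\le\frac14N^4\tau(f)^2=4\lambda^2$, and
$$\|x\|_1\|x^2\|_2\le2\lambda^2\le\tfrac12\lambda^{3/2}.$$
Thus $x$ is nearly square-zero.

Next we estimate $\|x\|_4^4=\|x^*x\|_2^2$. For $(i,j)\ne(i',j')$, Proposition \ref{projection} (ii) gives $\tau(f_{ij}f_{i'j'})=\tau(f)^2$. As $v^*v$ and $vv^*$ are dominated by $f$,
$$\|v_{ij}^*v_{i'j'}\|_2\le\tau(f),\qquad\tau(v_{ij}^*v_{ij}\,v_{i'j'}^*v_{i'j'})\le\tau(f)^2.$$
We split $x^*x=\sum v_{ij}^*v_{i'j'}$ into three mutually orthogonal parts.
\begin{itemize}
\item The terms with $i=i'$ and $j=j'$ have weight zero. Their sum has squared norm at most $\lambda+N^4\tau(f)^2$.
\item The terms with exactly one of these equalities fall into at most $2N^2$ weights, with $N$ terms in each. They contribute at most $2N^4\tau(f)^2$.
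\item The remaining terms have distinct weights. They contribute at most $N^4\tau(f)^2$.
\end{itemize}
Altogether $\|x\|_4^4\le\lambda+64\lambda^2\le1$.

Both partial traces of $v$ vanish, so
$$(\psi\otimes\psi)v=(1-\delta)^2\,\big((\Psi_\nu\otimes\Psi_\nu)f\big)\otimes e_{12}\otimes e_{12}.$$
Since $T\sqrt\nu=\sqrt\delta$, orthogonality of weights and Proposition \ref{projection} (iii) give
$$\langle(\Phi_0\otimes\Phi_0)x,x\rangle\ge(1-\delta)^2(1-2\sqrt\delta)\|x\|_2^2.$$

Now regard $B_0\otimes B_0^{\op}$ as a direct summand of $B\otimes B$, of trace $1/4$. Then $x$ is still nearly square-zero, $\|x\|_4\le1$ and $\|x\|_2^2=\lambda/4\ge2^{-8}$. The partial traces of $x$ vanish, so $(\Phi\otimes\Phi)x=(1-\delta)^2(\Phi_0\otimes\Phi_0)x$. Finally, $(1-\delta)^4(1-2\sqrt\delta)\ge1-6\sqrt\delta$.
\end{proof}

\section{When the tensor products are McDuff}

It remains to turn almost invariance under a Markov map into asymptotic centrality in a factor. We use operator-valued semicircular elements and a standard spectral gap argument. For a related use of infinite tensor products to control central sequences, see \cite{IoanaSpaas}.

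\begin{proposition}\label{factor}
Let $\Phi$ be an ergodic Markov map on a separable tracial algebra $R$. There are a constant $C$ and a separable II$_1$ factor $M\supseteq R$, generated by $R$, a self-adjoint element $s$ and two unitaries $a_1,a_2$ commuting with $R$, such that for every tracial algebra $P$:

(i) $\|y-E_{R\vt P}(y)\|_2\le C\sum_{i=1}^2\|[y,a_i\otimes1]\|_2$ for $y\in M\vt P$;

(ii) $\|[y,s\otimes1]\|_2^2=2\langle y-(\Phi\otimes\id)y,y\rangle$ for $y\in R\vt P$.
\end{proposition}

\begin{proof}
The map $\Phi$ is normal and completely positive, and $\tau(\Phi(x)y)=\tau(x\Phi(y))$. For such a map, Shlyakhtenko's construction (\cite[Section 2]{Shlyakhtenko}) gives a tracial algebra $\tilde R\supseteq R$, generated by $R$ and a self-adjoint $R$-valued semicircular element $s$, with $E_R(sys)=\Phi(y)$ for $y\in R$. Expanding the square gives (ii).

Let
$$M=\tilde R\ast_R(R\vt L(\mathbb F_2)),$$
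and let $a_1,a_2$ be the generators of $\mathbb F_2$. The space $L^2(M)\ominus L^2(R)$ is the orthogonal sum of the subspaces $L^2(R)g$, $g\ne1$, and the closed spans of
$$g_0(\tilde R\ominus R)g_1\cdots(\tilde R\ominus R)g_l,\qquad l\ge1,\quad g_0,\dots,g_l\in\mathbb F_2,\quad g_1,\dots,g_{l-1}\neq1.$$
Let $I$ be the set of these subspaces. Conjugation by $\mathbb F_2$ permutes them, with cyclic or trivial stabilizers. So $\ell^2(I)$ is weakly contained in the regular representation of $\mathbb F_2$, and it has no almost invariant vectors. For $y\in M\vt P$, consider the function on $I$ that records the norms of the components of $y$ in the spaces $H\otimes L^2(P)$, $H\in I$. Its norm is $\|y-E_{R\vt P}(y)\|_2$, and $a_i$ moves it by at most $\|[y,a_i\otimes1]\|_2$. This proves (i).

By (i) and (ii), a central element of $M$ lies in $R$ and is fixed by $\Phi$, so it is a scalar. As $M$ is tracial and contains $L(\mathbb F_2)$, it is a II$_1$ factor.
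\end{proof}

We now choose triples $(B_n,\Phi_n,x_n)$, $n\ge1$, from Theorem \ref{blocks} with $K=n+3$. For a finite set $S\subseteq\mathbb N$ put $E_S=\bigotimes_{n\in S}E(\Phi_n)$, with $E_\emptyset=\mathbb C$. At stage $n$ we apply Lemma \ref{successive} to the finitely many spaces $E_S$, $S\subseteq\{1,\dots,n-1\}$, with $c=c_{n+3}$ and $\eta=2^{-n}$. We use the smallest of the resulting numbers $\epsilon$ in Theorem \ref{blocks}. By induction,
\begin{equation}\label{sum}
\gamma(E_S)\le\sum_{n\in S}2^{-n}\qquad\text{for every finite }S\subseteq\mathbb N.
\end{equation}

For $J\subseteq\mathbb N$ put
$$R_J=\overline{\bigotimes_{n\in J}}\,B_n,\qquad\Phi_J=\bigotimes_{n\in J}\Phi_n.$$
The space $L^2(R_J)$ has an orthonormal basis of elementary tensors of eigenvectors of the $\Phi_n$, with almost all legs equal to $1$. So $\Phi_J$ is an ergodic Markov map. Let $M_J$ be the factor that Proposition \ref{factor} attaches to it.

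\begin{theorem}\label{MainResult}
Let $l\ge1$ and $J_1,\dots,J_l\subseteq\mathbb N$. Then $M_{J_1}\vt\cdots\vt M_{J_l}$ is McDuff if and only if $J_i\cap J_j$ is infinite for some $i\ne j$.
\end{theorem}

\begin{proof}
{\bf ``If'':} It suffices to show that $M_J\vt M_{J'}$ is McDuff when $J\cap J'$ is infinite. For $n\in J\cap J'$, regard $x_n\in B_n\otimes B_n$ as an element of $R_J\vt R_{J'}$. It commutes with both copies of $\mathbb F_2$, and with all copies of $B_m$ for $m\ne n$. As operators on $L^2$ we have $\Phi_n\otimes\id\ge\Phi_n\otimes\Phi_n$. So Proposition \ref{factor} (ii) and Theorem \ref{blocks} (ii) give
$$\|[x_n,s\otimes1]\|_2^2\le12/\sqrt n.$$
The same holds for the semicircular element of $M_{J'}$. Now Lemma \ref{test} applies.

\medskip

{\bf ``Only if'':} Suppose that all intersections $J_i\cap J_j$, $i\neq j$, are finite. Let $M$, $R$ and $\Phi$ be the tensor products of the $M_{J_i}$, the $R_{J_i}$ and the $\Phi_{J_i}$. Let $y,y'\in M_\omega$ be contractions. Apply Proposition \ref{factor} to each of the $l$ tensor factors. By (i) we can represent $y$ and $y'$ by sequences of contractions $y_m,y_m'\in R$. By (ii),
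\begin{equation}\label{invariant}
\lim_\omega\|y_m-\Phi(y_m)\|_2=\lim_\omega\|y'_m-\Phi(y'_m)\|_2=0.
\end{equation}

Let $n_0$ be so large that every $n>n_0$ belongs to at most one $J_i$. Choose $\rho\in[\frac12,1)$ larger than all eigenvalues of $\Phi_1,\dots,\Phi_{n_0}$ other than $1$. Consider an elementary tensor of eigenvectors whose eigenvalue under $\Phi$ exceeds $\rho$. By ergodicity, its legs with index $n\le n_0$ are scalars. Its other legs lie in the spaces $E(\Phi_n)$, and each index $n>n_0$ occurs at most once. Therefore the spectral subspace of $\Phi$ for $(\rho,1]$ is contained in the closure of the directed union
$$E=\bigcup\big\{E_S\;\big|\;S\subseteq(J_1\cup\dots\cup J_l)\setminus\{1,\dots,n_0\}\text{ finite}\big\}.$$
By (\ref{invariant}), the $\|\cdot\|_2$-distances from $y_m$ and $y_m'$ to $E$ tend to $0$ along $\omega$. By (\ref{sum}), $\gamma(E)\le2^{-n_0}$. Since $\|ab\|_1\le\|a\|_2\|b\|_2$, it follows that
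$$\|[y,y']\|_1=\lim_\omega\|[y_m,y_m']\|_1\le2^{-n_0}.$$
As $n_0$ can be arbitrarily large, $M_\omega$ is abelian. By Theorem \ref{McDuffThm}, $M$ is not McDuff.
\end{proof}

The Main Theorem, and with it a counterexample to \cite[Conjecture D]{Marrakchi}, is the following special case.

\begin{corollary}
For every infinite $J\subseteq\mathbb N$, the factor $M_J$ is not McDuff and $M_J\vt M_J$ is McDuff.
\end{corollary}

\begin{proof}
Apply Theorem \ref{MainResult} with $l=1$, and then with $l=2$ and $J_1=J_2=J$.
\end{proof}

\begin{corollary}
There are continuum many separable non-McDuff II$_1$ factors with McDuff tensor square, no two of which are stably isomorphic.
\end{corollary}

\begin{proof}
Take continuum many infinite subsets of $\mathbb N$ with pairwise finite intersections. If $M_{J'}$ is an amplification of $M_J$ for two members $J,J'$ of this family, then $M_J\vt M_{J'}$ is an amplification of a McDuff factor, hence McDuff. By Theorem \ref{MainResult}, $J=J'$.
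\end{proof}

Finally, one can prescribe which pairs of non-McDuff factors have a McDuff product.

\begin{corollary}
For every countable graph without loops there are separable non-McDuff II$_1$ factors $M_v$, indexed by its vertices, with the following property. The tensor product of the $M_v$ over a non-empty finite set of vertices is McDuff if and only if two of these vertices are adjacent.
\end{corollary}

\begin{proof}
Assign pairwise disjoint infinite subsets of $\mathbb N$ to the edges. Let $J_v$ be the union of the sets assigned to the edges at $v$, and apply Theorem \ref{MainResult} to $M_v=M_{J_v}$.
\end{proof}

\end{document}
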